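\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{coroll}[theorem]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Hy}{\mathbb H^3}
\newcommand{\Sp}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\Beta}{\mathrm B}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\fp}{f.p.}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Hausdorff dimension and degenerating cusps]{Hausdorff dimension, degenerating cusps, and asymptotics under strong convergence of Kleinian groups}
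\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For Kleinian groups that converge strongly to a geometrically finite group of infinite covolume, we determine the asymptotics of the Hausdorff dimension of the limit sets. This turns the continuity theorems of Canary--Taylor and McMullen for such limits into an expansion with explicit constants and a power-saving error. If the limiting dimension is $\delta$ and a cusp of rank $k$ is replaced by a loxodromic element of complex length $\lambda$, then the dimension acquires a singular term of homogeneity $|\lambda|^{2\delta-k}$. For cusps of rank one there is a transition at $\delta=3/2$. Below this value the singular term dominates, and it changes sign at a unique critical angle of approach. The proof needs neither a Markov partition nor the spectral theory of the Laplacian.
\end{abstract}

\maketitle
\tableofcontents

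\section{Introduction}

The Hausdorff dimension of the limit set of a Kleinian group links fractal geometry to the dynamics of the geodesic flow and to the spectrum of the Laplacian. Its dependence on the group has therefore been studied from many sides. Much is known about deformations that keep all parabolic elements parabolic. At the groups where new cusps appear, the available results are almost exclusively statements about continuity. In this article we find the asymptotic behavior of the dimension at these groups.

\subsection*{Motivation}

Let $\Gamma\subseteq\mathrm{PSL}_2(\C)$ be a torsion-free, non-elementary, geometrically finite Kleinian group of infinite covolume, and let $\delta<2$ be the Hausdorff dimension of its limit set. Analyticity of the dimension under cusp-preserving deformations goes back to Ruelle~\cite{Ru} and has been extended to several classes of groups in~\cite{AR,BCK,HS}. See also~\cite{ST} for differentiability in variable curvature.

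Cusps can be destroyed in two ways. A cusp of rank one can be opened to a short geodesic, as happens at the geometrically finite boundary points of quasi-Fuchsian space and Schottky space. A cusp of rank two can be closed by Dehn filling. Both cases are covered by the notion of a sequence of groups $\Gamma_n=\rho_n(\Gamma)$ that converges \emph{strongly} to $\Gamma$ (see Section~\ref{sec:strong}). Let $\delta_n$ be the dimension of the limit set of $\Gamma_n$. For the $j$-th cusp of $\Gamma$ we fix a primitive parabolic element $\gamma_j$ and write $\lambda_{j,n}$ for the complex length of $\rho_n(\gamma_j)$.

Bishop and Jones~\cite{BJ} proved lower semicontinuity of the dimension. Canary and Taylor~\cite{CT} and McMullen~\cite{M1} showed that $\delta_n\to\delta$ if $\delta\geq1$. For $\delta<1$, McMullen showed that this can fail, and that it holds if the convergence is \emph{radial}, i.e., if $\Rea\lambda_{j,n}\geq c|\lambda_{j,n}|$ for some $c>0$. These theorems do not give the size or the sign of $\delta_n-\delta$. The closest quantitative results that we know of are the following.

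\begin{itemize}
\item If $\Gamma$ is a Fuchsian lattice and all $\Gamma_n$ are Fuchsian, then $\delta_n(1-\delta_n)$ is a small Laplace eigenvalue. Such eigenvalues are governed by the lengths of the short geodesics~\cite{DPRS,Bu}. See also the families studied in~\cite{M3}.
\item For quadratic Julia sets, Havard and Zinsmeister~\cite{HZ} found the order of growth of the derivative of the dimension at the parabolic parameter $1/4$. Jaksztas~\cite{Ja} treated non-real directions of approach, and Jaksztas and Zinsmeister~\cite{JZ} treated real parabolic parameters with two petals. The counterparts of our exponent $2\delta-1$ and of the dependence on the direction appear in these works.
\end{itemize}

To our knowledge, the asymptotics of $\delta_n-\delta$ for a general Kleinian group have remained open. Two obstacles stand in the way of the methods just mentioned. There is no evident coding of the limit sets that is valid for $\Gamma$ and all $\Gamma_n$ at once. Moreover, the bottom of the $L^2$-spectrum of $\Gamma\backslash\Hy$ does not detect $\delta$ if $\delta\leq1$.

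\subsection*{Main results}

For $\delta>1$ we allow every strongly convergent sequence. For $\delta\leq1$ we request that
\begin{equation}\label{eq:hyp}
\Rea\lambda_{j,n}\geq|\lambda_{j,n}|^{a}\qquad\text{for some $a\in(1,2\delta)$, all $j$ and all large $n$.}
\end{equation}
Since $\delta>1/2$ in the presence of cusps, this is weaker than radial convergence. It cannot be relaxed to any $a>2\delta$ (Remark~\ref{rem:sharp}). Let $v_n$ be the vector of the differences between the matrix entries of $\rho_n(g)$ and those of $g$, where $g$ runs through a generating set. We first give an informal version of the main result. The error term is specified in Theorem~\ref{thm:main}.

\begin{theorem}\label{thmA}
There are a real-linear form $\ell$ and constants $\kappa_j>0$, independent of the sequence, such that
\[
\delta_n-\delta=\ell(v_n)+\sum_j\kappa_jZ_j(\lambda_{j,n})+\text{terms of higher order}.
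\]
The function $Z_j$ depends only on $\delta$ and on the rank and shape of the $j$-th cusp. The constant $\kappa_j$ is the square of the Patterson--Sullivan mass of this cusp, divided by the total Bowen--Margulis mass.
\end{theorem}

For a cusp of rank one and $\delta\neq3/2$ we have $Z_j(\lambda)=|\lambda|^{2\delta-1}I_\delta(\arg\lambda)$, where
\begin{equation}\label{eq:I}
I_\delta(\theta)=\fp\int_\R\bigl(2\cosh(t\cos\theta)-2\cos(t\sin\theta)\bigr)^{-\delta}\,dt
\end{equation}
is a Hadamard finite part. For a cusp of rank two and shape $\tau$ we have
\begin{equation}\label{eq:Z2}
Z_j(\lambda)=\frac{\Beta(\delta/2,\delta/2)^2\tan(\pi\delta/2)}{2\Ima\tau}\,|\lambda|^{2\delta-2},
\end{equation}
where $\Beta$ is the beta function.

The consequences are simplest if only one cusp degenerates and $v_n=O(|\lambda_n|^2)$. The latter holds in every holomorphic one-parameter family for which the trace of $\gamma_j$ is a local coordinate.

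\begin{coroll}\label{corB}
Suppose that $\lambda_n=\lambda_{j,n}\neq0$ for one index $j$, that the other cusps remain parabolic, and that $v_n=O(|\lambda_n|^2)$. Set $\kappa=\kappa_j$. If the cusp has rank two, then $\delta_n-\delta\sim\kappa Z_j(\lambda_n)<0$. If it has rank one and $\arg\lambda_n\to\theta$, then the following statements hold.
\begin{enumerate}
\item If $\delta<3/2$ and $|\theta|<\pi/2$, then $(\delta_n-\delta)/|\lambda_n|^{2\delta-1}\to\kappa I_\delta(\theta)$. There is an angle $\theta_*\in(0,\pi/2)$, depending only on $\delta$, such that this limit is negative for $|\theta|<\theta_*$ and positive for $|\theta|>\theta_*$.
\item If $\delta=3/2$ and $|\theta|<\pi/2$, then $(\delta_n-\delta)/(|\lambda_n|^2\log|\lambda_n|)\to\frac\kappa4\cos2\theta$.
\item If $\delta>3/2$ and $|\theta|<\pi/2$, then $(\delta_n-\delta-\ell(v_n))/|\lambda_n|^{2\delta-1}\to\kappa I_\delta(\theta)$.
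\item If $1<\delta<3/2$ and $|\theta|=\pi/2$, then, with $\zeta$ the Riemann zeta function,
\[
\delta_n-\delta\sim2\kappa\,\zeta(2\delta-1)\,\Beta\bigl(\tfrac12,\delta-\tfrac12\bigr)\Bigl(\frac{|\lambda_n|^2}{2\pi\Rea\lambda_n}\Bigr)^{2\delta-1}.
\]
\end{enumerate}
\end{coroll}

Thus, under radial approach to a cusp of rank one, the dimension is differentiable as a function of the trace precisely if $\delta>3/2$. For $\delta<3/2$ its optimal H\"older exponent is $\delta-1/2$.

We now outline the proof, which has three steps.

In the first step we collect all windings around a degenerating cusp in a single operator, the \emph{cusp sum}, and compare it with its parabolic limit. The difference is a Riemann sum for $Z_j$.

In the second step we show that the Patterson--Sullivan measures converge with a rate. For this we use the cusp sums to build a transfer operator that contracts derivatives. Regaining uniform contraction by summing over cusp excursions is a known device for Fuchsian groups~\cite{BS,PW}, and the stability argument is in the tradition of~\cite{LY,KL}. A partition of unity takes the place of a coding.

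In the third step we construct smooth functions whose cusp sums vanish near the limit set and whose total is a coboundary. They measure the flux of the Bowen--Margulis measure, regarded as a current in the sense of Ruelle and Sullivan~\cite{RS}. Integrating them against the Patterson--Sullivan measure of $\Gamma_n$ gives an equation for $\delta_n-\delta$ and identifies the constants $\kappa_j$.

Section~\ref{sec:prelim} collects background material, and Section~\ref{sec:cusps} describes the geometry of a degenerating cusp. The three steps occupy Sections~\ref{sec:sums}--\ref{sec:flux}. In Section~\ref{sec:main} we state and prove the detailed form of Theorem~\ref{thmA} and deduce Corollary~\ref{corB}. Section~\ref{sec:examples} treats the Hecke groups and the Apollonian gasket.

\section{Elements of the theory of Kleinian groups}\label{sec:prelim}

All statements that involve $n$ are meant for large $n$. Implied constants in $O(\cdot)$ and $\lesssim$ never depend on $n$. The letter $\eta$ stands for an arbitrarily small positive number, on which implied constants may depend.

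\subsection{Conformal measures}\label{sec:conf}

We use the ball model of $\Hy$, with origin $o$ and boundary sphere $\Sp$. We write $|x-x'|$ for the chordal distance and $|g'|$ for the conformal derivative of a M\"obius map $g$. For functions on $\Sp$ we set
\[
T_{g,s}f=|g'|^s\,f\circ g,\qquad T_g=T_{g,\delta},\qquad \|f\|_{C^1}=\|f\|_\infty+\|\nabla f\|_\infty.
\]
A measure on $\Sp$ is \emph{conformal of exponent $s$} for a group if it is invariant under $T_{g,s}$ for all elements $g$ of the group.

From now on let $\Gamma$ be as in the introduction, with limit set $\Lambda$. Every point of $\Lambda$ is conical or bounded parabolic~\cite{BM}. We use the following results of Sullivan~\cite{S1,S2}.
\begin{itemize}
\item The series $\sum_{g\in\Gamma}e^{-s\,d(o,go)}$ converges for $s>\delta$. Every conformal probability measure has exponent at least $\delta$.
\item There is exactly one conformal probability measure $\mu$ on $\Lambda$ without atoms at the parabolic points. It has exponent $\delta$ and support $\Lambda$, and it is non-atomic and ergodic.
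\item The Bowen--Margulis measure $|x-x'|^{-2\delta}\,d\mu(x)\,d\mu(x')\,dt$ descends to a flow-invariant measure of finite mass $M$ on the unit tangent bundle of $\Gamma\backslash\Hy$.
\end{itemize}

\subsection{Cusps}

Let the finitely many groups $P_j$ represent the conjugacy classes of maximal parabolic subgroups of $\Gamma$. Let $p_j$ be the fixed point and $k_j$ the rank of $P_j$. It is classical that $2\delta>k_j$. We choose a M\"obius map $\sigma_j\colon\C\cup\{\infty\}\to\Sp$ with $\sigma_j(\infty)=p_j$ that identifies $P_j$ with the translations by
\[
L_j=\Z\qquad\text{or}\qquad L_j=\Z+\tau_j\Z,\quad\Ima\tau_j>0,
\]
and $\gamma_j$ with the translation by $1$. The measure $\nu_j=|\sigma_j'|^{-\delta}\sigma_j^*\mu$ on $\C$ is $L_j$-invariant, and its support is compact modulo $L_j$. We set
\[
A_j=\nu_j(\C/L_j),\qquad\kappa_j=A_j^2/M.
\]

\subsection{Strong convergence}\label{sec:strong}

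Let $\rho_n\colon\Gamma\to\Gamma_n$ be surjective homomorphisms onto torsion-free Kleinian groups. The convergence $\Gamma_n\to\Gamma$ is \emph{strong} if $\rho_n(g)\to g$ for all $g\in\Gamma$ and $\Gamma_n\to\Gamma$ in the Chabauty topology. We suppose this throughout, together with~\eqref{eq:hyp} if $\delta\leq1$. In particular, some fixed neighborhood of the identity meets every $\Gamma_n$ trivially.

By~\cite[Theorem~4.1]{M1}, the groups $\Gamma_n$ are geometrically finite and their limit sets $\Lambda_n$ converge to $\Lambda$ in the Hausdorff topology. We let $\mu_n$ be the non-atomic conformal probability measure on $\Lambda_n$. Its exponent is $\delta_n$.

To define $v_n$ we fix lifts to $\mathrm{SL}_2(\C)$ of finitely many generators of $\Gamma$ and use the nearby lifts of their images. The complex lengths are normalized by
\[
\tr^2\rho_n(\gamma_j)=4\cosh^2(\lambda_{j,n}/2),\qquad\Rea\lambda_{j,n}\geq0,\qquad\lambda_{j,n}\to0.
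\]
For $\lambda=\lambda_{j,n}\neq0$ we have $\Rea\lambda>0$, since $\Gamma_n$ has no elliptic elements. We set $\omega_{j,n}=2\pi i/\lambda$ and
\[
y_{j,n}=\begin{cases}\Ima\omega_{j,n}&\text{if }k_j=1,\\|\omega_{j,n}|&\text{if }k_j=2,\end{cases}
\qquad
\eps_{j,n}=\begin{cases}y_{j,n}^{\,k_j-2\delta}&\text{if }\delta>1,\\|\lambda|^{2\delta}/\Rea\lambda&\text{if }\delta\leq1.\end{cases}
\]
For $\lambda=0$ we set $y_{j,n}=\infty$ and $\eps_{j,n}=0$, and we interpret all other formulas as limits. Finally,
\[
\eps_n=|v_n|+\sum_j\eps_{j,n}.
\]
Since $\Ima\omega_{j,n}=2\pi\Rea\lambda/|\lambda|^2$, in all cases
\begin{equation}\label{eq:sizes}
|\lambda|\lesssim1/y_{j,n},\qquad y_{j,n}^{\,k_j-2\delta}\lesssim\eps_{j,n},\qquad|\lambda|^2\lesssim|v_n|.
\end{equation}

\section{Degenerating cusps}\label{sec:cusps}

In this section and the next we fix a cusp and omit its index $j$, except in $\eps_{j,n}$. We often abbreviate $\lambda_n,\omega_n,y_n$ to $\lambda,\omega,y$.

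\subsection{Cylinder coordinates}

Let $\mathcal C_n=\C/\omega_n\Z$, and let $\mathcal C_n=\C$ if $\lambda_n=0$.

\begin{lemma}\label{lem:chart}
There are M\"obius maps $\sigma_n$ and groups $L_n=\Z$ (if $k=1$) or $L_n=\Z+\tau_n\Z$ (if $k=2$) with the following properties.
\begin{enumerate}
\item The quantities $\lambda_n^2,\sigma_n,\tau_n$ are the values at $v_n$ of fixed holomorphic functions, whose values at $0$ are $0,\sigma,\tau$.
\item The map
\[
\pi_n(u)=\sigma_n\Bigl(\frac2{\lambda_n}\tanh\frac{\lambda_nu}2\Bigr)
\]
is a conformal bijection from $\mathcal C_n$ onto the complement of the fixed points of $\rho_n(P)$. It identifies $\rho_n(P)$ with the translations by $L_n$.
\item We have $y_n\to\infty$. If $k=2$ and $\lambda_n\neq0$, then $\omega_n\in L_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\sigma^{-1}\rho_n(\gamma)\sigma=\exp X$ with $X$ traceless and close to $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. The basis $(Xe_2,e_2)$ is close to the standard basis, and in it
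\[
X=\begin{pmatrix}0&1\\\lambda^2/4&0\end{pmatrix}.
\]
Let $\sigma_n$ be $\sigma$ composed with this change of basis. If $k=2$, the logarithm of the second generator commutes with $X$ and hence equals $\tau_nX$ for some $\tau_n$. All these operations are holomorphic in the matrix entries, which shows~(i). The addition theorem for $\tanh$ shows that $\exp(tX)$ acts by $u\mapsto u+t$. This yields~(ii).

Suppose that along a subsequence $\lambda_n\neq0$, $\omega_n\notin L_n$ and the distance from $\omega_n$ to $L_n$ is bounded. Let $t_n\in L_n$ be nearest to $\omega_n$. We may suppose that $t_n-\omega_n\to c$. The element of $\rho_n(P)$ given by $t_n$ acts on $\mathcal C_n$ as the translation by $t_n-\omega_n$. It therefore converges to the translation by $c$ in the chart $\sigma$. Chabauty convergence gives $c\in L$, and then $c=0$ by the choice of $t_n$. So nontrivial elements of $\Gamma_n$ tend to the identity, which is impossible. This proves~(iii) for both ranks.
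\end{proof}

In particular, $\eps_n\to0$. Hausdorff convergence controls $\Lambda_n$ only on bounded parts of the cylinder. The next lemma rules out limit points elsewhere.

\begin{lemma}\label{lem:strip}
Let $k=1$, and choose $R$ such that $\sigma^{-1}(\Lambda\setminus\{p\})$ lies in the strip $|\Ima u|<R$. Then $\pi_n^{-1}(\Lambda_n)$ lies in the image of this strip in $\mathcal C_n$.
\end{lemma}

\begin{proof}
Choose a point $q$ on a geodesic with endpoints in $\Lambda\setminus\{p\}$, and points $q_n\to q$ on geodesics with endpoints in $\Lambda_n$. Fix $r>0$ such that every nontrivial element of $\Gamma_n$ moves $q_n$ by more than $2r$. Let $U_n$ be the set of points that $\rho_n(\gamma)$ moves by at most $r$. It is a horoball or a tube of large radius, and it misses the orbit $\Gamma_nq_n$.

The nearest point projection $\pr$ from the exterior of $U_n$ to $\partial U_n$ is $1$-Lipschitz and extends continuously to $\pi_n(\mathcal C_n)$. The map $\pr\circ\,\pi_n\colon\mathcal C_n\to\partial U_n$ commutes with all translations of $\mathcal C_n$ and converges near $0$ to the corresponding map for $\Gamma$. It is therefore uniformly bi-Lipschitz, and we use it to identify $\partial U_n$ with $\mathcal C_n$. We claim that the set $Y_n=\pr(\Gamma_nq_n)$ has the following two properties, with $C$ independent of $n$.

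First, any two points of $Y_n$ are joined by a chain in $Y_n$ with steps of length at most $C$. Indeed, $\Gamma_n$ is generated by elements that move $q_n$ by a bounded amount.

Second, each point of $Y_n$ is within distance $C$ of $\pi_n^{-1}(\Lambda_n)$. Indeed, every orbit point lies on a geodesic with endpoints in $\Lambda_n$. By convexity, the distance to $U_n$ is non-decreasing along one of the two rays from that point. As $U_n$ is a horoball or a tube of radius at least $1$, this distance is at least $t-O(1)$ at time $t$. The projection contracts exponentially in the distance, so the projected ray has bounded length.

By Hausdorff convergence and $\Z$-invariance, $\pi_n^{-1}(\Lambda_n)$ misses the region $R\leq|\Ima u|\leq R+4C$. Hence $Y_n$ misses the region $R+C<|\Ima u|<R+3C$. These strips embed in $\mathcal C_n$ because $y_n\to\infty$. Since $\pr(q_n)$ lies in $|\Ima u|<R$, all of $Y_n$ lies in $|\Ima u|\leq R+C$. The lemma follows because $\Lambda_n$ is contained in the closure of the orbit.
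\end{proof}

\subsection{Cusp sums and unfolding}

Let $\bar L_n$ be the image of $L_n$ in $\mathcal C_n$. The \emph{cusp sums} of a function $f$ on $\Sp$ are
\begin{align*}
S_{n,s}f(z)&=\sum_{t\in\bar L_n}|\pi_n'(z+t)|^sf(\pi_n(z+t)),\\
S_sf(z)&=\sum_{t\in L}|\sigma'(z+t)|^sf(\sigma(z+t)).
\end{align*}
Fix $\psi\in C_c^\infty(\C)$, $\psi\geq0$, whose $L$-translates sum to $1$ on the strip of Lemma~\ref{lem:strip} if $k=1$, and on $\C$ if $k=2$. Let $\psi_n=\psi$ if $k=1$. If $k=2$, let $\psi_n$ be $\psi$ composed with the real-linear map that sends $(1,\tau_n)$ to $(1,\tau)$. Fix a closed disk $K$ whose interior contains all supports. For functions $h$ on $K$ we set
\[
E_nh=\bigl(\psi_n|\pi_n'|^{-\delta_n}h\bigr)\circ\pi_n^{-1},\qquad Eh=\bigl(\psi|\sigma'|^{-\delta}h\bigr)\circ\sigma^{-1},
\]
extended by zero to $\Sp$. The measures $\mu_n$ and $\mu$ are conformal and non-atomic. With Lemma~\ref{lem:strip} we obtain, for all bounded Borel functions $f$,
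\begin{equation}\label{eq:unfold}
\mu_n(f)=\mu_n(E_nS_{n,\delta_n}f),\qquad\mu(f)=\mu(ES_\delta f),\qquad\mu(E1)=A.
\end{equation}
By Lemma~\ref{lem:chart}(i),
\begin{equation}\label{eq:E}
\|E_nh-Eh\|_\infty\lesssim(|v_n|+|\delta_n-\delta|)\,\|h\|_{C^1(K)}.
\end{equation}

\subsection{Long windings}

We set
\[
W(u)=\frac\lambda2\coth\frac{\lambda u}2,\qquad G_s(u)=|W'(u)|^s=\Bigl|\frac{\lambda}{2\sinh(\lambda u/2)}\Bigr|^{2s},
\]
so that $\pi_n=\sigma_n(1/W)$. Let $d(u)$ be the distance from $u$ to $0$ in $\mathcal C_n$. For bounded $s>0$ we have
\begin{equation}\label{eq:G}
|\pi_n'|^s\lesssim G_s\lesssim d^{-2s},\qquad|W|\lesssim d^{-1}+|\lambda|,\qquad|\nabla\log G_s|=2s|W|.
\end{equation}
We call $t\in L_n$ \emph{near} if $|t|\leq y/4$. The near elements inject into $\bar L_n$. We call the remaining elements of $\bar L_n$ \emph{far}. They satisfy $d(t)\geq y/4$.

\begin{lemma}\label{lem:tail}
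There is $r=r(\eta)>0$ such that $\sum_{t\text{ far}}G_s(t)\lesssim\eps_{j,n}^{1-\eta}$ for all $s\geq\delta-r$.
\end{lemma}

\begin{proof}
As $G_1\leq1$ on far elements, it suffices to consider $s=\delta-r$. If $k=2$, choosing shortest representatives in $L_n$ bounds the sum by $O(y^{2-2s})$, which suffices.

Let $k=1$. The terms with $|t|\geq1/\Rea\lambda$ are $O(|\lambda|^{2s}e^{-s|t|\Rea\lambda})$. They contribute $O(|\lambda|^{2s}/\Rea\lambda)=O(|\omega|^{2-2s}/y)$. For the other terms, a nearest point $m\omega$ of $\omega\Z$ satisfies $|m\omega|\leq2|t|$ and hence $|m|\leq|\omega|/y$. By~\eqref{eq:G}, the terms with a given $m\neq0$ contribute $O((|m|y)^{1-2s})$, and those with $m=0$ contribute $O(y^{1-2s})$. Thus the sum is $O(y^{1-2s})$ if $s>1$, which settles the case $\delta>1$. If $\delta\leq1$, then $s<1$, and the sum is
\[
O(|\omega|^{2-2s}/y)=O(\eps_{j,n}|\lambda|^{-2r}).
\]
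This suffices because $\eps_{j,n}\leq|\lambda|^{2\delta-a}$ by~\eqref{eq:hyp}.
\end{proof}

The next statement and its proof are due to McMullen~\cite{M1} for $\delta\geq1$ and for radial convergence.

\begin{prop}\label{prop:cont}
We have $\delta_n\to\delta$.
\end{prop}

\begin{proof}
Along a subsequence let $\delta_n\to s$ and $\mu_n\to\mu_\infty$ weakly. Then $\mu_\infty$ is $\Gamma$-conformal of exponent $s$ and supported in $\Lambda$. Hence $s\geq\delta$. By~\eqref{eq:unfold}, \eqref{eq:G} and Lemma~\ref{lem:tail}, for large fixed $N$ the complement of $\pi_n(\{|u|\leq N\})$ has $\mu_n$-measure $O(N^{k-2\delta+\eta})+o(1)$. So $\mu_\infty$ has no atom at $p$. This applies to every cusp. Therefore $\mu_\infty=\mu$ and $s=\delta$.
\end{proof}

\begin{remark}\label{rem:sharp}
The identities~\eqref{eq:unfold} do not rely on~\eqref{eq:hyp}. For $k=1$, $z\in K$ and $|t|\leq1/\Rea\lambda$ we have $|\pi_n'(z+t)|\gtrsim|\lambda|^2$. Further, $\mu_n(E_n1)\gtrsim1$, since finitely many translates of $\{E1>0\}$ cover $\Lambda$. Taking $f=1$ gives $|\lambda|^{2\delta_n}\lesssim\Rea\lambda$. So if $0<\Rea\lambda_n\leq|\lambda_n|^a$ with $a>2\delta$, then $\delta_n$ does not converge to $\delta$.
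\end{remark}

\section{Expansion of the cusp sums}\label{sec:sums}

Let $V$ be the real span of $L$, with Lebesgue measure $dt$ normalized so that $L$ has covolume $1$. Set $V_\lambda=\R$ if $k=1$, and $V_\lambda=\C/\omega\Z$ if $k=2$. We define $Z(0)=0$ and
\begin{equation}\label{eq:Z}
Z(\lambda)=\fp\int_{V_\lambda}\Bigl|\frac{\lambda}{2\sinh(\lambda t/2)}\Bigr|^{2\delta}dt.
\end{equation}
Here the finite part is the constant term in the expansion, in powers of $r$ and $\log r$, of the integral over the complement of the $r$-ball around $0$. For continuous $f$ we further set
\[
c(f)=\lim_{u\to\infty}|u|^{2\delta}|\sigma'(u)|^\delta f(\sigma(u)).
\]

\begin{prop}\label{prop:sums}
The following estimates hold uniformly for $z\in K$.
\begin{enumerate}
\item There is $r=r(\eta)>0$ such that for all $f\in C^1(\Sp)$ and all $s\in\C$ with $|s-\delta|\leq r$,
\[
|S_{n,s}f(z)-S_sf(z)|\lesssim\eps_n^{1-\eta}\|f\|_{C^1}.
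\]
\item For each $f\in C^\infty(\Sp)$ there is a function $\ell_f(z,v)$, real-linear in $v$ and of class $C^1$ in $z$, such that
\[
S_{n,\delta}f(z)-S_\delta f(z)=c(f)Z(\lambda_n)+\ell_f(z,v_n)+O\bigl(\eps_n^{2-\eta}+\eps_{j,n}^{1-\eta}/y_n\bigr).
\]
\end{enumerate}
Moreover, $|Z(\lambda_n)|\lesssim\eps_n^{1-\eta}$.
\end{prop}

\begin{proof}
Let $F(w)=|\frac{d}{dw}\sigma_n(1/w)|^sf(\sigma_n(1/w))$. The terms of $S_{n,s}f(z)$ are the values at $u=z+t$ of
\[
\Phi_\lambda(u)=G_s(u)F(W(u)).
\]
We regard $\lambda$ as a free parameter, so that $\Phi_0(u)=|u|^{-2s}F(1/u)$, and we set
\[
S^0(z)=\sum_{t\in L_n}\Phi_0(z+t).
\]
This series can be differentiated termwise in $(z,\sigma_n,\tau_n)$ as often as the regularity of $f$ permits. Indeed, a derivative in $\tau_n$ produces a factor $O(|t|)$ together with a derivative in $u$, which gains a factor $|t|^{-1}$. Hence $S^0-S_sf=O(|v_n|\|f\|_{C^1})$. For smooth $f$, this difference is linear in $v_n$ up to $O(|v_n|^2)$, with smooth coefficients. It remains to compare $S_{n,s}f$ with $S^0$ for $\lambda\neq0$.

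For bounded $u$ we have $\Phi_\lambda(u)-\Phi_0(u)=O(|\lambda|^2\|f\|_{C^1})$, and $\Phi_\lambda(u)$ is smooth in $(\lambda^2,u)$ if $f$ is smooth. For $1\leq|u|\leq\pi/|\lambda|$ we have
\begin{equation}\label{eq:scale}
\Phi_\lambda(u)=|u|^{-2s}\,G_*(\lambda^2u^2)\,F\bigl(W_*(\lambda^2u^2)/u\bigr).
\end{equation}
Here
\[
G_*(\xi)=\Bigl|\frac{\sqrt\xi/2}{\sinh(\sqrt\xi/2)}\Bigr|^{2s}\qquad\text{and}\qquad W_*(\xi)=\frac{\sqrt\xi}2\coth\frac{\sqrt\xi}2
\]
are smooth on $|\xi|\leq\pi^2$. All points within bounded distance of a near element satisfy $|u|\leq\pi/|\lambda|$.

\emph{Proof of (i).} By~\eqref{eq:scale}, a near element $t\neq0$ contributes $O(|\lambda t|^2|t|^{-2\Rea s})\|f\|_{C^1}$ to $S_{n,s}f-S^0$. As $|\lambda t|\leq\pi/2$, we may replace $|\lambda t|^2$ by $|\lambda t|^b$, where $b=(1-\eta)\min(2,2\delta-k)$. For small $r$ the resulting series converges. So the near elements contribute $O(|\lambda|^b)\|f\|_{C^1}$, and $|\lambda|^b\lesssim\eps_n^{1-\eta}$ by~\eqref{eq:sizes}. The far terms of $S_{n,s}f$ are bounded by Lemma~\ref{lem:tail} and~\eqref{eq:G}. The terms of $S^0$ with $|t|>y/4$ contribute $O(y^{k-2\Rea s})\|f\|_\infty$. This proves~(i).

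\emph{Proof of (ii).} Let $s=\delta$. We first treat $\sigma_n$ and $\tau_n$ as constants, and we normalize $dt$ by $L_n$. Let $Q\subseteq V$ be the fundamental interval or parallelogram of $L_n$ centered at $0$. For $t\neq0$ set
\[
R_t(\lambda^2,z)=\Phi_\lambda(z+t)-F(0)\int_{t+Q}G_\delta.
\]
Then
\begin{equation}\label{eq:split}
S_{n,\delta}f(z)-S^0(z)=F(0)\widetilde Z+\Phi_\lambda(z)-\Phi_0(z)+\sum_{t\in\bar L_n\setminus0}R_t(\lambda^2,z)-\sum_{t\in L_n\setminus0}R_t(0,z),
\end{equation}
where
\[
\widetilde Z=\int_{V_\lambda\setminus Q}G_\delta\,dt-\int_{V\setminus Q}|t|^{-2\delta}dt.
\]
The estimates from the proof of~(i), applied to integrals over cells, give $|\widetilde Z|\lesssim\eps_n^{1-\eta}$. We have $\fp\int_V|t|^{-2\delta}dt=0$ and
\begin{equation}\label{eq:taylor}
G_\delta(t)=|t|^{-2\delta}\Bigl(1-\frac\delta{12}\Rea(\lambda^2t^2)+O(|\lambda t|^4)\Bigr).
\end{equation}
Therefore
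\[
Z-\widetilde Z=\fp\int_Q\bigl(G_\delta-|t|^{-2\delta}\bigr)dt
\]
is real-linear in $\lambda^2$ up to $O(|\lambda|^4)$. The same is true of $\Phi_\lambda(z)-\Phi_0(z)$. In particular, $|Z|\lesssim\eps_n^{1-\eta}$.

For far $t$, the bounds~\eqref{eq:G} give $R_t(\lambda^2,z)=O(G_\delta(t)/y)$. Also $R_t(0,z)=O(|t|^{-2\delta-1})$. So the elements that are not near contribute $O(\eps_{j,n}^{1-\eta}/y)$ to the two sums in~\eqref{eq:split}.

Now let $t\neq0$ be near. In~\eqref{eq:scale}, each derivative with respect to the real or imaginary part of $\lambda^2$ costs a factor $|u|^2$. Replacing the last factor by $F(0)$, or moving $u$ by a bounded amount, changes~\eqref{eq:scale} and these derivatives by terms that are smaller by a factor $|u|^{-1}$. Hence the derivatives of $R_t$ of order $m=1,2$ in $\lambda^2$ are $O(|t|^{2m-1-2\delta})$. Taylor's formula gives
\[
R_t(\lambda^2,z)-R_t(0,z)=\Rea\bigl(\lambda^2a_t(z)\bigr)+O(|\lambda|^4|t|^{3-2\delta}),
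\]
where $a_t$ and its first derivatives in $(z,\sigma_n,\tau_n)$ are $O(|t|^{1-2\delta})$. Since $k+3-2\delta>0$, the remainders sum to $O(|\lambda|^4y^{k+3-2\delta})=O(y^{k-1-2\delta})$. For the first terms we distinguish two cases.
\begin{itemize}
\item If $2\delta-k>1$, then $\sum_{t\in L_n\setminus0}a_t$ converges in $C^1$. Extending the sum from the near elements to all of $L_n\setminus0$ costs $O(|\lambda|^2y^{k+1-2\delta})=O(y^{k-1-2\delta})$.
\item If $2\delta-k\leq1$, then the whole sum of $\Rea(\lambda^2a_t)$ over the near elements is $O(y^{k-1-2\delta}\log y)$.
\end{itemize}
By~\eqref{eq:sizes}, all these errors are $O(\eps_{j,n}^{1-\eta}/y)$.

Thus~\eqref{eq:split} is the sum of $F(0)Z$, a term that is real-linear in $\lambda^2$, and an admissible error. Finally we replace $(\sigma_n,\tau_n)$ by $(\sigma,\tau)$ in $F(0)$, in $dt$ and in the linear term. This turns $F(0)$ into $c(f)$ and costs $O(|v_n|\eps_n^{1-\eta})$. Since $\lambda^2$ is linear in $v_n$ up to $O(|v_n|^2)$, statement~(ii) follows.
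\end{proof}

\section{Stability of the conformal measure}\label{sec:stab}

We now consider all cusps together and write $S^j$, $E^j$, $c_j$, $Z_j$ for the objects attached to the $j$-th cusp. We set
\[
e_n=\eps_n^{1-\eta}+|\delta_n-\delta|.
\]
By Proposition~\ref{prop:cont}, $e_n\to0$. Conformality, \eqref{eq:unfold}, \eqref{eq:E} and Proposition~\ref{prop:sums}(i) show that for fixed $g\in\Gamma$ and all $f\in C^1(\Sp)$,
\begin{equation}\label{eq:almost}
|(\mu_n-\mu)(f-T_gf)|+|(\mu_n-\mu)(f-E^jS^j_\delta f)|\lesssim e_n\|f\|_{C^1}.
\end{equation}

\subsection{A contracting transfer operator}

\begin{lemma}\label{lem:LY}
There is a positive linear operator $\mathcal L$ on $C^1(\Sp)$ such that $\mu(\mathcal Lf)=\mu(f)$,
\[
|(\mu_n-\mu)(f-\mathcal Lf)|\lesssim e_n\|f\|_{C^1}\qquad\text{and}\qquad\|\mathcal Lf\|_{C^1}\leq\tfrac18\|f\|_{C^1}+C\|f\|_\infty.
\]
\end{lemma}

\begin{proof}
We construct countably many open sets $U$ that cover $\Lambda$, each with an operator $\mathcal L_U$ and a number $w_U$, such that $\sum_Uw_U\leq1/8$ and
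\begin{equation}\label{eq:piece}
\|\mathcal L_U(\varphi f)\|_{C^1}\leq w_U\|\nabla f\|_\infty+C_\varphi\|f\|_\infty
\end{equation}
for all $\varphi\in C_c^\infty(U)$ with $0\leq\varphi\leq1$.

The ray from $o$ to a conical point returns to the thick part infinitely often. There it is within a uniform distance of $\Gamma o$. Hence there is $C_0$ such that every conical point lies in infinitely many of the sets
\[
U_g=\bigl\{gx: |g'(x)|<C_0e^{-d(o,go)}\bigr\},\qquad g\in\Gamma.
\]
For $U=U_g$ we take $\mathcal L_U=T_g$. By the chain rule, \eqref{eq:piece} holds with $w_U=(C_0e^{-d(o,go)})^{\delta+1}$. These numbers are summable. After discarding finitely many $g$, their sum is at most $1/16$.

Enumerate the parabolic points as $x_m=g_mp_{j(m)}$ with $m\geq1$. For a neighborhood $U$ of $x_m$ and $j=j(m)$ we take $\mathcal L_U=E^jS^j_\delta T_{g_m}$. The terms of $\nabla\mathcal L_U(\varphi f)$ in which the derivative falls on $f$ are bounded by
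\[
C_m\|\nabla f\|_\infty\sup_{z\in K}\sum_t|\sigma_j'(z+t)|^{\delta+1},
\]
where the sum is over those $t\in L_j$ with $g_m\sigma_j(z+t)\in U$. This is a tail of a convergent series. For small $U$ we therefore obtain~\eqref{eq:piece} with $w_U=2^{-m-4}$.

Choose a finite subcover and subordinate functions $\varphi_U$ that sum to $1$ near $\Lambda$. Set $\mathcal Lf=\sum_U\mathcal L_U(\varphi_Uf)$. The claims follow from~\eqref{eq:unfold}, \eqref{eq:almost}, \eqref{eq:piece} and $\Lambda_n\to\Lambda$.
\end{proof}

\subsection{Rate of convergence}

\begin{prop}\label{prop:rate}
For all $f\in C^1(\Sp)$ we have $|\mu_n(f)-\mu(f)|\lesssim e_n\|f\|_{C^1}$.
\end{prop}

\begin{proof}
Let $\|\cdot\|_*$ be the norm dual to that of $C^1(\Sp)$, and assume that $\|\mu_n-\mu\|_*/e_n\to\infty$ along a subsequence. We may suppose that the functionals $D_n=(\mu_n-\mu)/\|\mu_n-\mu\|_*$ have a weak-$*$ limit $D$. Then $D(1)=0$, and $D$ annihilates all functions that vanish near $\Lambda$. By~\eqref{eq:almost} and Lemma~\ref{lem:LY}, $D$ is invariant under $\mathcal L$ and all $T_g$.

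We first show that $D\neq0$. Choose $f_n$ with $\|f_n\|_{C^1}\leq1$ and $D_n(f_n)\geq3/4$. We may suppose that $(f_n)$ converges uniformly. For a large fixed $m$ and all large $n$,
\[
|D_n(f_n-f_m)|\leq\|\mathcal L(f_n-f_m)\|_{C^1}+o(1)\leq\tfrac14+C\|f_n-f_m\|_\infty+o(1)\leq\tfrac12.
\]
Thus $D(f_m)\geq1/4$.

We next show that $D$ is bounded on $L^1(\mu)$. Since $\mu$ has support $\Lambda$, for every $r>0$ there is $C_r$ such that all real $f\neq0$ satisfy
\[
\max_\Lambda|f|<N,\qquad\text{where }N=r\|f\|_{C^1}+C_r\mu(|f|).
\]
By a smooth truncation we find $\tilde f$ that equals $f$ near $\Lambda$ and satisfies $\|\tilde f\|_\infty\leq2N$ and $\|\tilde f\|_{C^1}\leq\|f\|_{C^1}$. If $r$ is small, then $f^{(1)}=\mathcal L\tilde f$ satisfies
\[
D(f^{(1)})=D(f),\qquad\mu(|f^{(1)}|)\leq\mu(|f|),\qquad\|f^{(1)}\|_{C^1}\leq\tfrac12\|f\|_{C^1}+C'\mu(|f|).
\]
Iterating this construction gives $|D(f)|\leq2C'\mu(|f|)$.

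Hence $D$ has a bounded density with respect to $\mu$. The density is $\Gamma$-invariant, so it is constant by ergodicity. It vanishes because $D(1)=0$. This contradicts $D\neq0$.
\end{proof}

\section{The flux identity}\label{sec:flux}

This section concerns only the group $\Gamma$. Let $l_j=(\log|\sigma_j'|)\circ\sigma_j^{-1}$. This function is $\mu$-integrable by~\eqref{eq:unfold}, since $\sum_{t\in L_j\setminus0}|t|^{-2\delta}\log|t|$ converges.

\begin{prop}\label{prop:flux}
There are functions $f_j\in C^\infty(\Sp)$, one for each cusp, and finitely many pairs $(g_i,h_i)\in\Gamma\times C^\infty(\Sp)$ such that
\begin{enumerate}
\item $\sum_jf_j=\sum_i(T_{g_i}h_i-h_i)$ near $\Lambda$,
\item $S^j_\delta f_j=0$ near $\sigma_j^{-1}(\Lambda\setminus\{p_j\})$,
\item $c_j(f_j)=-A_j/2$,
\item $\sum_j\mu(l_jf_j)+\sum_i\mu(\log|g_i'|\cdot T_{g_i}h_i)=M/2$.
\end{enumerate}
\end{prop}

\begin{proof}
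For a smooth compactly supported $1$-form $\alpha$ on $\Hy$ we define its \emph{flux}
\[
\mathcal F\alpha(x)=\int_\Lambda\Bigl(\int_{x'}^x\alpha\Bigr)\frac{d\mu(x')}{|x-x'|^{2\delta}},\qquad x\in\Sp,
\]
where the inner integral is taken along the geodesic. The inner integral is smooth in $(x',x)$ and vanishes near the diagonal. So $\mathcal F\alpha$ is smooth. From $|gx-gx'|^2=|g'(x)||g'(x')||x-x'|^2$ we obtain
\begin{equation}\label{eq:F}
T_g\mathcal F\alpha=\mathcal F(g^*\alpha)\quad\text{for }g\in\Gamma,\qquad\mathcal F(d\phi)=0\quad\text{for }\phi\in C_c^\infty(\Hy).
\end{equation}

Let $\mathcal N$ be the $1$-neighborhood of the convex hull of $\Lambda$. Choose horoballs at the points $p_j$ whose distinct $\Gamma$-translates are disjoint. Let $\chi_j\colon\Hy\to[0,1]$ be a smooth function of the Busemann function at $p_j$ that is supported in the $j$-th horoball and equals $1$ on a smaller one. We write $\phi^g=\phi\circ g^{-1}$ and fix representatives for the cosets in $\Gamma/P_j$. By geometric finiteness there is $\chi\in C_c^\infty(\Hy)$ such that
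\begin{equation}\label{eq:pou}
\sum_{g\in\Gamma}\chi^g+\sum_j\sum_{g\in\Gamma/P_j}\chi_j^g=1\qquad\text{on }\mathcal N.
\end{equation}
We set
\[
u_g=\mathcal F(\chi^g\,d\chi),\qquad u_{j,g}=\mathcal F(\chi_j^g\,d\chi),\qquad f_j=\sum_{g\in\Gamma/P_j}T_gu_{j,g}.
\]
Only finitely many of the functions $u_g$ and $u_{j,g}$ are nonzero. For the pairs $(g_i,h_i)$ we take the corresponding pairs $(g,u_g/2)$ and $(g,u_{j,g})$.

\emph{Proof of (i).} If $x$ is close to $\Lambda$ and $x'\in\Lambda$, then the geodesic from $x'$ to $x$ meets the support of $\chi$ only within $\mathcal N$. Multiplying~\eqref{eq:pou} by $d\chi$ thus gives
\[
\sum_gu_g+\sum_{j,g}u_{j,g}=\mathcal F(d\chi)=0\qquad\text{near }\Lambda.
\]
By~\eqref{eq:F}, $T_gu_g=\mathcal F(\chi\,d\chi^{g^{-1}})=-u_{g^{-1}}$. Hence
\[
\sum_i(T_{g_i}h_i-h_i)=\sum_jf_j-\sum_gu_g-\sum_{j,g}u_{j,g},
\]
which proves~(i).

\emph{Proof of (ii) and (iii).} We have $f_j=\mathcal F\alpha_j$, where $\alpha_j=\sum_{g\in\Gamma/P_j}\chi_j\,d(\chi\circ g)$. By~\eqref{eq:pou},
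\begin{equation}\label{eq:exact}
\sum_{p\in P_j}p^*\alpha_j=\chi_j\,d(1-\chi_j)=-\tfrac12\,d(\chi_j^2)\qquad\text{on }\mathcal N.
\end{equation}
In the upper half-space coordinates given by $\sigma_j$,
\begin{equation}\label{eq:chartflux}
|\sigma_j'(z)|^\delta f_j(\sigma_j(z))=\int_\C\Bigl(\int_{z'}^z\alpha_j\Bigr)\frac{d\nu_j(z')}{|z-z'|^{2\delta}}.
\end{equation}
Summing over the $L_j$-translates of $z$ replaces $\alpha_j$ by $\sum_pp^*\alpha_j$. The interchange of sum and integral is justified because the same expression with absolute values is the cusp sum of a bounded function. If $z$ is close to the support of $\nu_j$, then the geodesic from $z'$ to $z$ meets the support of $\chi_j$ only within $\mathcal N$. Moreover, $\chi_j$ vanishes near both of its ends. So~\eqref{eq:exact} yields~(ii).

As $z\to\infty$ in~\eqref{eq:chartflux}, only bounded $z'$ contribute. Therefore
\[
c_j(f_j)=\int_\C\Bigl(\int_{z'}^\infty\alpha_j\Bigr)d\nu_j(z')=-\frac12\int_{\C/L_j}\Bigl(\int_{z'}^\infty d(\chi_j^2)\Bigr)d\nu_j(z')=-\frac{A_j}2.
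\]

\emph{Proof of (iv).} We index the summands in~\eqref{eq:pou} as $\chi_a$, with $a$ in the disjoint union of $\Gamma$ and the sets $\Gamma/P_j$. Let
\[
b(q,x)=\log\frac{1-|q|^2}{|q-x|^2}.
\]
This function grows at unit speed along geodesics towards $x$, and it satisfies $b(gq,gx)=b(q,x)-\log|g'(x)|$. The function $b(q,x)+l_j(x)$ is $P_j$-invariant. We may therefore define functions $b_a$ by
\[
b_{\mathrm{id}}=b,\qquad b_{P_j}=b+l_j,\qquad b_{ga}(gq,gx)=b_a(q,x).
\]
Their differences do not depend on $q$, and
\begin{equation}\label{eq:diff}
(b_{\mathrm{id}}-b_g)(gx)=-\log|g'(x)|,\qquad(b_{\mathrm{id}}-b_{gP_j})(gx)=-\log|g'(x)|-l_j(x).
\end{equation}

Regard $(q,x)$ as the unit tangent vector at $q$ that points to $x$. The function $\beta=\sum_a\chi_ab_a$ is $\Gamma$-invariant. By~\eqref{eq:pou}, on the support of the Bowen--Margulis measure its derivative along the flow is
\begin{equation}\label{eq:beta}
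\dot\beta=1+\sum_{a\neq a'}\chi_{a'}\dot\chi_a\,(b_a-b_{a'}).
\end{equation}
Distinct horoballs are disjoint. Hence the contributing pairs $(a,a')$ form finitely many free $\Gamma$-orbits, represented by $(\mathrm{id},g)$, $(\mathrm{id},gP_j)$ and $(gP_j,\mathrm{id})$. The terms of one orbit have the Bowen--Margulis integral
\[
\mu\bigl((b_a-b_{a'})\,\mathcal F(\chi_{a'}d\chi_a)\bigr),
\]
and they are absolutely integrable because $l_j\in L^1(\mu)$. By~\eqref{eq:diff}, this integral equals $-\mu(\log|g'|\cdot T_gu_g)$ for the first type. For the second type it equals $-\mu((\log|g'|+l_j)\,T_gu_{j,g})$. The third type gives the same value as the second, since $\mathcal F(\chi\,d\chi_j^g)=-u_{j,g}$.

In particular, $\dot\beta$ is integrable. Its ergodic averages converge almost everywhere, and by recurrence their limit is zero. So $\dot\beta$ has integral zero. Integrating~\eqref{eq:beta} now gives
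\[
0=M-2\sum_i\mu(\log|g_i'|\cdot T_{g_i}h_i)-2\sum_j\mu(l_jf_j).\qedhere
\]
\end{proof}

\section{Asymptotics of the Hausdorff dimension}\label{sec:main}

We can now give the detailed form of Theorem~\ref{thmA}. We use the notation of Section~\ref{sec:prelim} and the functions $Z_j$ from~\eqref{eq:Z}.

\begin{thm}\label{thm:main}
Let $\Gamma$ be a torsion-free, non-elementary, geometrically finite Kleinian group of infinite covolume. There is a real-linear form $\ell$ with the following property. Suppose that $\Gamma_n\to\Gamma$ strongly, and that~\eqref{eq:hyp} holds if $\delta\leq1$. Then, for every $\eta>0$,
\[
\delta_n-\delta=\ell(v_n)+\frac1M\sum_jA_j^2\,Z_j(\lambda_{j,n})+O\Bigl(\eps_n^{2-\eta}+\sum_j\frac{\eps_{j,n}^{1-\eta}}{y_{j,n}}\Bigr).
\]
Further, $|\mu_n(f)-\mu(f)|\lesssim\eps_n^{1-\eta}\|f\|_{C^1}$ for all $f\in C^1(\Sp)$.
\end{thm}

\subsection{Proof of Theorem~\ref{thm:main}}

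We integrate Proposition~\ref{prop:flux}(i) against $\mu_n$. Since $\Lambda_n\to\Lambda$ and $\mu_n$ is conformal for $\Gamma_n$, we obtain
\begin{equation}\label{eq:master}
\sum_j\mu_n(f_j)+\sum_i\mu_n\bigl((T_{\rho_n(g_i),\delta_n}-T_{g_i})h_i\bigr)=0.
\end{equation}
Below, $\ell(v_n)$ denotes various real-linear forms in $v_n$ that do not depend on the sequence. Let
\[
r_n=e_n^2+\sum_j\eps_{j,n}^{1-\eta}/y_{j,n}.
\]

By Taylor's formula, $(T_{\rho_n(g_i),\delta_n}-T_{g_i})h_i$ is linear in $(\delta_n-\delta,v_n)$ with smooth coefficients, up to $O(e_n^2)$. By Proposition~\ref{prop:rate}, integrating the linear part against $\mu$ instead of $\mu_n$ costs $O(e_n^2)$. Hence the $i$-th term of the second sum in~\eqref{eq:master} is
\[
(\delta_n-\delta)\,\mu(\log|g_i'|\cdot T_{g_i}h_i)+\ell(v_n)+O(r_n).
\]

For the first sum, \eqref{eq:unfold}, Proposition~\ref{prop:flux}(ii) and $\Lambda_n\to\Lambda$ give
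\[
\mu_n(f_j)=\mu_n\bigl(E^j_n(S^j_{n,\delta_n}f_j-S^j_\delta f_j)\bigr).
\]
The function $s\mapsto S^j_{n,s}f_j-S^j_sf_j$ is holomorphic near $\delta$. By Proposition~\ref{prop:sums}(i) and Cauchy's estimate, its values at $\delta_n$ and $\delta$ differ by $O(e_n^2)$. Proposition~\ref{prop:sums}(ii) therefore shows that, on $K$,
\[
S^j_{n,\delta_n}f_j-S^j_\delta f_j=(\delta_n-\delta)\,S^j_\delta(l_jf_j)+c_j(f_j)Z_j(\lambda_{j,n})+\ell_{f_j}(\cdot,v_n)+O(r_n).
\]
The three explicit terms have $C^1$-norm $O(e_n)$. By~\eqref{eq:E} and Proposition~\ref{prop:rate}, we may replace $E^j_n$ by $E^j$ and $\mu_n$ by $\mu$ at a cost of $O(e_n^2)$. With~\eqref{eq:unfold} and Proposition~\ref{prop:flux}(iii) we find
\[
\mu_n(f_j)=(\delta_n-\delta)\,\mu(l_jf_j)-\tfrac12A_j^2Z_j(\lambda_{j,n})+\ell(v_n)+O(r_n).
\]

Inserting both expansions in~\eqref{eq:master} and using Proposition~\ref{prop:flux}(iv) yields
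\[
\frac M2(\delta_n-\delta)=\frac12\sum_jA_j^2Z_j(\lambda_{j,n})+\ell(v_n)+O(r_n).
\]
Since $e_n\to0$ and $|Z_j(\lambda_{j,n})|\lesssim\eps_n^{1-\eta}$, it follows that $e_n\lesssim\eps_n^{1-\eta}$. As $\eta$ is arbitrary, this proves the expansion. The estimate for the measures follows from Proposition~\ref{prop:rate}.\qed

\subsection{Evaluation of the singular terms}\label{sec:eval}

Away from the values of $\delta$ at which a logarithm occurs, the finite part~\eqref{eq:Z} is the meromorphic continuation in $\delta$ of the convergent integral for $0<\delta<k/2$.

For $k=2$, the substitution $z=(1-e^{-\lambda t})^{-1}$ turns this integral into
\[
\frac{|\lambda|^{2\delta-2}}{\Ima\tau}\int_\C|z(1-z)|^{\delta-2}\,d^2z.
\]
The last factor is the classical complex beta integral, with value $\frac12\Beta(\frac\delta2,\frac\delta2)^2\tan\frac{\pi\delta}2$. This proves~\eqref{eq:Z2}. The value is negative for $1<\delta<2$.

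For $k=1$ and $\theta=\arg\lambda$, we rescale $t$ by $|\lambda|$ and use~\eqref{eq:taylor}. With $I_\delta$ as in~\eqref{eq:I}, we obtain
\begin{equation}\label{eq:Z1}
Z(\lambda)=\begin{cases}|\lambda|^{2\delta-1}I_\delta(\theta)&\text{if }\delta\neq3/2,\\[1mm]|\lambda|^2\bigl(I_{3/2}(\theta)+\tfrac14\cos(2\theta)\log|\lambda|\bigr)&\text{if }\delta=3/2.\end{cases}
\end{equation}

\begin{lemma}\label{lem:I}
The function $I_\delta$ is even and continuous on $(-\pi/2,\pi/2)$ and has the following properties.
\begin{enumerate}
\item For $\delta\neq3/2$ we have $I_\delta(0)=2^{1-2\delta}\,\Beta(\delta,\frac12-\delta)$.
\item For $1/2<\delta<3/2$ it increases strictly on $[0,\pi/2)$, from a negative value to $+\infty$.
\item For $\delta>1$ and $|\theta|\to\pi/2$,
\[
I_\delta(\theta)\sim2\zeta(2\delta-1)\,\Beta\bigl(\tfrac12,\delta-\tfrac12\bigr)\,(2\pi\cos\theta)^{1-2\delta}.
\]
\end{enumerate}
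\end{lemma}

\begin{proof}
Evenness is clear. Continuity follows from~\eqref{eq:taylor} and the exponential decay of the integrand. For $\delta<1/2$ we have
\[
I_\delta(0)=2\int_0^\infty e^{-\delta t}(1-e^{-t})^{-2\delta}dt=2\Beta(\delta,1-2\delta).
\]
The duplication formula gives~(i), and this value is negative for $1/2<\delta<3/2$.

For $0<\theta<\pi/2$ and $t\neq0$, the $\theta$-derivative of $\cosh(t\cos\theta)-\cos(t\sin\theta)$ is
\[
-t^2\sin\theta\cos\theta\Bigl(\frac{\sinh(t\cos\theta)}{t\cos\theta}-\frac{\sin(t\sin\theta)}{t\sin\theta}\Bigr)<0.
\]
For $\delta<3/2$, the difference $I_\delta(\theta)-I_\delta(0)$ is thus a convergent integral of a strictly increasing function of $\theta$. It tends to $+\infty$ by monotone convergence, because $(2-2\cos t)^{-\delta}$ is not integrable at $2\pi$. This proves~(ii).

For~(iii) let $\omega=2\pi ie^{-i\theta}$ and $y=\Ima\omega=2\pi\cos\theta$. We split $\R$ according to the nearest point $m\omega$ of $\omega\Z$. The part with $m=0$ stays bounded. For $m\neq0$ we substitute $t=m\Rea\omega+yt'$. The integrand times $y^{2\delta}$ tends to $(t'^2+m^2)^{-\delta}$ and is dominated by a multiple of this function. The limit has integral $|m|^{1-2\delta}\Beta(\frac12,\delta-\frac12)$. Summing over $m$ gives~(iii).
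\end{proof}

\subsection{Proof of Corollary~\ref{corB}}

If $k=2$, or if $k=1$ and $|\theta|<\pi/2$, then $y_n\asymp|\lambda_n|^{-1}$ and $\eps_n\asymp|\lambda_n|^{\min(2,2\delta-k)}$. Since $2\delta-k<3$, the error in Theorem~\ref{thm:main} is $o(|\lambda_n|^{2\delta-k})$. The linear term is $O(|\lambda_n|^2)$. The statement for rank two and statements (i)--(iii) now follow from~\eqref{eq:Z2}, \eqref{eq:Z1} and Lemma~\ref{lem:I}(ii).

In case~(iv) we have $|v_n|\lesssim y_n^{-2}$ and $\eps_n\asymp y_n^{1-2\delta}$. So the linear term and the error are $o(y_n^{1-2\delta})$, and Lemma~\ref{lem:I}(iii) completes the proof.\qed

\section{Two examples}\label{sec:examples}

In both examples we use McMullen's criterion~\cite{M1}: if discrete faithful representations converge algebraically to a geometrically finite group and the accidental parabolics converge radially, then the convergence is strong.

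\subsection{Fuchsian lattices and Hecke groups}

Let $\Gamma$ be a torsion-free Fuchsian lattice whose quotient surface has area $\mathcal A$. Then $\delta=1$ and $I_1(0)=-1$. The constants $\kappa_j$ do not change if $\mu$ is rescaled, so we may take Lebesgue measure on $\R$ for $\nu_j$. Then $A_j=1$. The Bowen--Margulis measure is half of the Liouville measure, which gives $M=\pi\mathcal A$. If the cusps are opened to funnels of widths $\lambda_j$, the singular term is therefore
\[
-\frac1{\pi\mathcal A}\sum_j\lambda_j.
\]
This agrees with the behavior of small eigenvalues under pinching in~\cite{Bu}.

For instance, consider the group generated by $z\mapsto z+w$ and $z\mapsto z/(wz+1)$, which has index two in the Hecke group of width $w$. For $w=2$ it is a lattice with $\mathcal A=2\pi$. For $w>2$ one cusp is opened, with $w=2\cosh(\lambda/4)$. As $w$ decreases to $2$, the dimension of the limit set is thus
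\[
1-\frac2{\pi^2}\sqrt{w-2}+O\bigl((w-2)^{1-\eta}\bigr).
\]

\subsection{The Apollonian gasket}

The Maskit slice parametrizes the groups $\Gamma_m$ generated by $z\mapsto z+2$ and $z\mapsto m+1/z$. At the boundary point $m=2i$ the second generator is parabolic, and the limit set is the Apollonian gasket~\cite{MSW}. Its dimension is $\delta=1.3056\ldots$, see~\cite{M3}. The complex length of the second generator satisfies $m=2i\cosh(\lambda/2)$, and the other cusps remain parabolic.

Write $m=2i+ire^{i\phi}$. Then $\lambda=2\sqrt r\,e^{i\phi/2}(1+O(r))$. Let $m$ tend to $2i$ within the slice, with $|\phi|$ bounded away from $\pi$. Theorem~\ref{thm:main} gives
\[
\dim\Lambda(\Gamma_m)=\delta+\kappa\,I_\delta(\phi/2)\,(4r)^{\delta-1/2}+O(r).
\]
So the dimension has a singularity of exponent $0.8056\ldots$ at the gasket. It decreases with infinite slope in the directions $|\phi|<2\theta_*$, and it increases with infinite slope in the directions $2\theta_*<|\phi|<\pi$.

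\begin{thebibliography}{99}

\bibitem{AR} J.~W. Anderson and A.~C. Rocha, \emph{Analyticity of Hausdorff dimension of limit sets of Kleinian groups}, Ann. Acad. Sci. Fenn. Math. \textbf{22} (1997).

\bibitem{BM} A.~F. Beardon and B.~Maskit, \emph{Limit points of Kleinian groups and finite sided fundamental polyhedra}, Acta Math. \textbf{132} (1974).

\bibitem{BJ} C.~J. Bishop and P.~W. Jones, \emph{Hausdorff dimension and Kleinian groups}, Acta Math. \textbf{179} (1997).

\bibitem{BS} R.~Bowen and C.~Series, \emph{Markov maps associated with Fuchsian groups}, Publ. Math. IH\'ES \textbf{50} (1979).

\bibitem{BCK} H.~Bray, R.~Canary and L.-Y. Kao, \emph{Pressure metrics for deformation spaces of quasifuchsian groups with parabolics}, arXiv:2006.06184.

\bibitem{Bu} M.~Burger, \emph{Small eigenvalues of Riemann surfaces and graphs}, Math. Z. \textbf{205} (1990).

\bibitem{CT} R.~D. Canary and E.~C. Taylor, \emph{Hausdorff dimension and limits of Kleinian groups}, Geom. Funct. Anal. \textbf{9} (1999).

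\bibitem{DPRS} J.~Dodziuk, T.~Pignataro, B.~Randol and D.~Sullivan, \emph{Estimating small eigenvalues of Riemann surfaces}, Contemp. Math. \textbf{64} (1987).

\bibitem{HZ} G.~Havard and M.~Zinsmeister, \emph{Thermodynamic formalism and variations of the Hausdorff dimension of quadratic Julia sets}, Comm. Math. Phys. \textbf{210} (2000).

\bibitem{HS} S.~Huo and W.~Shao, \emph{Markov maps and quasi-conformal deformations associated to geometrically finite Kleinian groups}, arXiv:2610.19533.

\bibitem{Ja} L.~Jaksztas, \emph{On the directional derivative of the Hausdorff dimension of quadratic polynomial Julia sets at $1/4$}, arXiv:1905.09126.

\bibitem{JZ} L.~Jaksztas and M.~Zinsmeister, \emph{On the derivative of the Hausdorff dimension of the Julia sets for $z^2+c$}, arXiv:1712.03102.

\bibitem{KL} G.~Keller and C.~Liverani, \emph{Stability of the spectrum for transfer operators}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{28} (1999).

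\bibitem{LY} A.~Lasota and J.~A. Yorke, \emph{On the existence of invariant measures for piecewise monotonic transformations}, Trans. Amer. Math. Soc. \textbf{186} (1973).

\bibitem{M1} C.~T. McMullen, \emph{Hausdorff dimension and conformal dynamics I: Strong convergence of Kleinian groups}, J. Differential Geom. \textbf{51} (1999).

\bibitem{M3} C.~T. McMullen, \emph{Hausdorff dimension and conformal dynamics III: Computation of dimension}, Amer. J. Math. \textbf{120} (1998).

\bibitem{MSW} D.~Mumford, C.~Series and D.~Wright, \emph{Indra's pearls}, Cambridge University Press, 2002.

\bibitem{PW} A.~Pohl and P.~Wabnitz, \emph{Selberg zeta functions, cuspidal accelerations, and existence of strict transfer operator approaches}, arXiv:2209.05927.

\bibitem{Ru} D.~Ruelle, \emph{Repellers for real analytic maps}, Ergodic Theory Dynam. Systems \textbf{2} (1982).

\bibitem{RS} D.~Ruelle and D.~Sullivan, \emph{Currents, flows and diffeomorphisms}, Topology \textbf{14} (1975).

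\bibitem{ST} B.~Schapira and S.~Tapie, \emph{Regularity of entropy, geodesic currents and entropy at infinity}, arXiv:1802.04991.

\bibitem{S1} D.~Sullivan, \emph{The density at infinity of a discrete group of hyperbolic motions}, Publ. Math. IH\'ES \textbf{50} (1979).

\bibitem{S2} D.~Sullivan, \emph{Entropy, Hausdorff measures old and new, and limit sets of geometrically finite Kleinian groups}, Acta Math. \textbf{153} (1984).

\end{thebibliography}

\end{document}
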